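\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ep}{\epsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\Res}{\mathop{\mathrm{Res}}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\large\textbf{Loop equations and the refined conifold gap for toric Calabi--Yau threefolds}}

\vspace{16pt}
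\textbf{Abstract}
\end{center}

\noindent\textsf{We prove the refined conifold gap conjecture, in every genus $g\geq 2$, for the refined Gromov--Witten potentials of smooth semi-projective toric Calabi--Yau threefolds with generic equivariant parameters. When the mirror curve acquires a node, the potential in the conifold frame has a single polar term, given by the Barnes double Gamma function. For local toric del Pezzo surfaces the result holds for all values of the parameters, and for local $\mathbb{P}^2$ it supplies the gap left open by Brini and Schuler. The proof rests on a vanishing theorem for cubic Hodge integrals, which we derive from linear and quadratic loop equations.}

\section{Introduction}

The conifold gap is a universal boundary condition for the Gromov--Witten potentials of a Calabi--Yau threefold. When the mirror acquires a node, one period $t$ vanishes. The potential of genus $g\geq 2$, continued from large radius and written in a frame where $t$ is a flat coordinate, is then expected to have only one polar term \cite{GV,HKQ}. For non-compact threefolds, the topological string has a refinement with two parameters $\ep_1,\ep_2$, and the usual theory corresponds to $\ep_1+\ep_2=0$. Krefl and Walcher \cite{KW} and Huang and Klemm \cite{HK} proposed that the gap survives the refinement:
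\begin{equation}\label{gap}
\widetilde F_g=\frac{\mathsf C_g}{t^{2g-2}}+\text{holomorphic},\qquad
\mathsf C_g=(2g-3)!\,[v^{2g-2}]\,\frac{1}{4\sinh(\ep_1v/2)\sinh(\ep_2v/2)}.
\end{equation}
The $\mathsf C_g$ are the asymptotic coefficients of the logarithm of the double Gamma function. This condition is used to fix the ambiguities when one integrates the refined holomorphic anomaly equations \cite{HK,HKK}.

The unrefined statement is now well understood. Brini proved it for local $\mathbb P^2$, using a system of repulsive particles \cite{Br}. Chen, Chen, Fang and Zong proved it for the topological recursion on nodal degenerations, with applications to toric mirror curves \cite{CCFZ1,CCFZ2}; see also \cite{XY}. Chang, Guo, You and Zhang treated the quintic \cite{CGYZ}. The gap for the pair $(\mathbb P^2,E)$, related to the limit $\ep_2\to0$, is the subject of \cite{Li}. For general $\ep_1,\ep_2$, the closest work is that of Brini and Schuler \cite{BS}. They defined the refined potentials of $X$ as the equivariant Gromov--Witten potentials of $X\times\mathbb C^2$. For local $\mathbb P^2$, they obtained the leading term of \eqref{gap} in all genera by reducing it to cubic Hodge integrals, and they verified the absence of the other poles in low genus. To our knowledge, the full statement has remained open even in this example.

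In this article we prove \eqref{gap} for all smooth semi-projective toric Calabi--Yau threefolds. The main results are Theorem~\ref{main} and Corollary~\ref{dP}.

When $\ep_1+\ep_2\neq0$, the potentials are no longer computed by the topological recursion on the mirror curve. We follow instead the point of view of Borot, Eynard and Orantin \cite{BEO}. There, the recursion is recast as local linear and quadratic loop equations, whose solution is pinned down by a normalization. The two-point function may be arbitrary, and an interacting model is a sum over graphs whose vertices are decoupled local models. We apply these ideas in three steps.
\begin{itemize}
\item[$\bullet$] The local model of a refined conifold is the \emph{ordinary} topological recursion for $x=\ep_1\ln(y-a_1)+\ep_2\ln(y-a_2)$. The loop equations and the normalization force its correlators to stay finite when $a_1$ and $a_2$ collide. This gives a vanishing theorem for cubic Hodge integrals (Proposition~\ref{model}).
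\item[$\bullet$] Any sum over graphs in which this model is coupled to regular vertices, through two-point functions of a suitable class, has a gap (Proposition~\ref{abstract}).
\item[$\bullet$] The refined potentials of a toric Calabi--Yau threefold are such sums (Section~\ref{S3}). Their two-point function falls in the required class because $t$ is a flat coordinate.
\end{itemize}
Section~\ref{S4} specializes the result to local del Pezzo surfaces, and Section~\ref{S5} contains our conclusions. Appendix~\ref{appA} gives checks in low genus, and Appendix~\ref{appB} lists the notations.

\section{An abstract gap theorem}\label{S2}

In this section we set $\kappa=\ep_1+\ep_2$ and assume $\ep_1\ep_2\kappa\neq0$. For cohomological field theories (CohFTs) we use the conventions of \cite{PPZ}. In particular, in the action of an $R$-matrix the legs carry $R^{-1}(\psi)$.

\subsection{Cubic Hodge vertices}

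Let $\lambda_i$ be the Hodge classes, and put:
\begin{equation}
\Lambda_g(w)=\sum_{i=0}^g(-1)^i\lambda_i\,w^{g-i},\qquad
\Theta_g=\frac{\Lambda_g(-\ep_1)\Lambda_g(-\ep_2)\Lambda_g(\kappa)}{(\ep_1\ep_2\kappa)^g}.
\end{equation}
These classes are multiplicative on boundary strata, once normalized to start with $1$. By Mumford's formula, multiplying a CohFT by $w^{-g}\Lambda_g(w)$ is the action of the scalar $R$-matrix whose inverse is \cite{Gi}:
\begin{equation}\label{stirling}
r_w(z)=\exp\Big(\sum_{k\geq1}\frac{B_{2k}}{2k(2k-1)}\,\frac{z^{2k-1}}{w^{2k-1}}\Big).
\end{equation}
This is also the Stirling series of $\Gamma(w/z)$.

\begin{definition}\label{vertex}
Let $h=h_1z+h_2z^2+\cdots$ with $h_1$ invertible, let $f_1,\ldots,f_n$ be power series in $z$, and assume $2g-2+n>0$. The \emph{vertex with dilaton shift $h$} is the finite sum:
\begin{equation}
\langle f_1,\ldots,f_n\rangle_g^h=\sum_{l\geq0}\frac{h_1^{2-2g-n-l}}{l!}\int_{\overline{\mathcal M}_{g,n+l}}\Theta_g\prod_{i=1}^nf_i(\psi_i)\prod_{j=n+1}^{n+l}\big(h_1\psi_j-h(\psi_j)\big).
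\end{equation}
We omit the superscript when $h=z/(1-z/\kappa)$.
\end{definition}

The vertex is homogeneous of degree $2-2g-n$ in $h$. For any series $f$ with $f(0)=0$:
\begin{equation}\label{var}
\partial_\varepsilon\big|_{\varepsilon=0}\langle f_1,\ldots,f_n\rangle_g^{h-\varepsilon f}=\langle f_1,\ldots,f_n,f\rangle_g^h.
\end{equation}
This is clear when $f=O(z^2)$, and for $f=z$ it is the dilaton equation.

\begin{proposition}\label{model}
\begin{itemize}
\item[$(i)$] If $n\geq1$ and $m_1,\ldots,m_n$ are positive integers with $\sum_im_i<2g-2+n$, then:
\begin{equation}
\Big\langle\frac1{\kappa-m_1z},\ldots,\frac1{\kappa-m_nz}\Big\rangle_g=0.
\end{equation}
\item[$(ii)$] For $g\geq2$, the vertex without insertions is $\langle\,\rangle_g=(-\ep_1\ep_2\kappa^3)^{1-g}\,\mathsf C_g$.
\end{itemize}
\end{proposition}

Part $(i)$ is responsible for the gap. Part $(ii)$ gives the leading coefficient, and an evaluation of this kind is obtained in \cite{BS} by comparison with the resolved conifold. We prove the two parts in \S~\ref{proofi} and \S~\ref{proofii}.

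\subsection{The spectral curve}

For $s\neq0$, let $a_1=\ep_1s$ and $a_2=-\ep_2s$. On the Riemann sphere with coordinate $y$, we consider:
\begin{equation}\label{curve}
x=\ep_1\ln(y-a_1)+\ep_2\ln(y-a_2),\qquad\omega_1^0=y\,\dd x,\qquad\omega_2^0=\frac{\dd y_1\,\dd y_2}{(y_1-y_2)^2}.
\end{equation}
The form $\dd x=\kappa y\,\dd y/((y-a_1)(y-a_2))$ has a single zero, at $y=0$. Let $\iota$ be the local involution at this point. Let $\omega_n^g$ be the correlators of the topological recursion \cite{EO}, with the kernel $-\frac12\int_{\iota(y)}^y\omega_2^0(y_0,\cdot)/(\omega_1^0(y)-\omega_1^0(\iota(y)))$. We call $(n,g)$ stable if $2g-2+n>0$.

Write $x=x(0)+\zeta^2/2$ and $\gamma=\frac{\dd y}{\dd\zeta}(0)$, so that $\gamma^2=-\ep_1\ep_2s^2/\kappa$. Define $\xi_k=(-\partial_x)^k(-\gamma/y)$. For a $1$-form $\theta$ without residue at $0$, let $\cL\theta$ be the formal Gaussian integral $(2\pi z)^{-1/2}\int e^{-\zeta^2/2z}\,\theta$. It satisfies $\cL(\dd\varphi)=z^{-1}\cL(\varphi\,\dd x)$.

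We use the following theorem \cite{Ey,DOSS}, valid on the sphere when $\dd x$ is meromorphic with a single, simple zero. The stable correlators are $\omega_n^g=\sum_{\mathbf k}\int\Omega_{g,n}\prod_i\psi_i^{k_i}\,\dd\xi_{k_i}(y_i)$. Here $\Omega$ is obtained from the trivial CohFT by the translation $z-z\cL(\dd y)$, followed by the $R$-matrix with $R^{-1}=-z\cL(\dd\xi_0)$.

\begin{lemma}\label{dico}
For stable $(n,g)$ with $n\geq1$:
\begin{equation}\label{elsv}
\omega_n^g=\gamma^{2-2g-n}\sum_{\mathbf k}\langle z^{k_1},\ldots,z^{k_n}\rangle_g\prod_{i=1}^n\dd\xi_{k_i}(y_i).
\end{equation}
For positive integers $m_i$, with $e^{mx/\kappa}\sim y^m$ at infinity and integrals over large circles:
\begin{equation}\label{moments}
\oint\omega_n^g\prod_{i=1}^n\frac{e^{m_ix(y_i)/\kappa}}{2\ii\pi}
=\gamma^{2-2g}\Big\langle\frac1{1-\frac{m_1z}\kappa},\ldots,\frac1{1-\frac{m_nz}\kappa}\Big\rangle_g\prod_{i=1}^nm_i\binom{\frac{m_i\ep_1}\kappa-1}{m_i-1}(-\kappa s)^{m_i-1}.
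\end{equation}
\end{lemma}
\textbf{Proof.} Integration by parts gives $R^{-1}=\gamma\,\cL(\dd x/y)$. This is the expansion of the Euler integral $\Gamma(-\ep_1/z)\Gamma(-\ep_2/z)/\Gamma(-\kappa/z)$, normalized to start with $1$. Hence $R^{-1}=r_{-\ep_1}r_{-\ep_2}r_\kappa$, which corresponds to $\Theta_g$. Next, we have:
\[
y\,\dd x=\kappa\,\dd y+(a_1+a_2)\,\dd x-a_1a_2\,\frac{\dd x}y.
\]
We apply $\cL$, and use $\cL(y\,\dd x)=z\cL(\dd y)$, $\cL(\dd x)=0$ and $a_1a_2=\kappa\gamma^2$. We find $\cL(\dd y)=\gamma R^{-1}(z)/(1-z/\kappa)$. So $\Omega$ is the class $\Theta_g$ with dilaton shift $\gamma z/(1-z/\kappa)$, and \eqref{elsv} follows by homogeneity.

Put $u=m/\kappa$. Integrating by parts again:
\[
\oint\frac{e^{ux}\,\dd\xi_k}{2\ii\pi}=u^k\,m\gamma\oint\frac{\dd y}{2\ii\pi}\,(y-a_1)^{u\ep_1-1}(y-a_2)^{u\ep_2-1}=u^k\,m\gamma\binom{u\ep_1-1}{m-1}(a_2-a_1)^{m-1}.
\]
Since $a_2-a_1=-\kappa s$, this gives \eqref{moments}. \hfill$\Box$

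\subsection{Loop equations and proof of Proposition~\ref{model}-$(i)$}\label{proofi}

Let $w_n^g=\omega_n^g/\prod_i\dd x(y_i)$ and $I=\{2,\ldots,n\}$. The linear and quadratic loop equations \cite[\S~2.5]{BEO} say that, for $y_I$ away from $0$, the two functions
\begin{gather}
w_n^g(y,y_I)+w_n^g(\iota(y),y_I),\label{lin}\\
w_{n+1}^{g-1}(y,\iota(y),y_I)+\sum_{J\subseteq I,\ 0\leq g'\leq g}w_{|J|+1}^{g'}(y,y_J)\,w_{n-|J|}^{g-g'}(\iota(y),y_{I\setminus J})\label{quad}
\end{gather}
are holomorphic at $y=0$. For the two unstable cases this is immediate from \eqref{curve}. The normalization is read from \eqref{elsv}: in each variable, a stable $\omega_n^g$ is a finite combination of the forms $\dd y/y^{l+1}$ with $l\geq1$. Its coefficients are Laurent polynomials in $s$.

\begin{lemma}\label{regular}
Let $(\ep_1,\ep_2)=(1,d-1)$ for an integer $d\geq2$. Then the stable $\omega_n^g$ with $n\geq1$ are polynomials in $s$.
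\end{lemma}

The proof uses symmetric functions of all the sheets of a covering, as in \cite{BE}. This device was applied to other limits in \cite{Mi,BBCKS}.

\medskip\noindent
\textbf{Proof.} We argue by induction on $2g-2+n$, and fix non-zero values of $y_I$. Let $y^{(1)},\ldots,y^{(d)}$ be the solutions of $\pi(y)=p$, where $\pi(y)=e^{x(y)}=(y-a_1)(y-a_2)^{d-1}$. For $1\leq k\leq d$, define:
\begin{equation}
E_k(p)=\sum_{\substack{K\subseteq\{1,\ldots,d\}\\|K|=k}}\ \sum_{(K_j,I_j,g_j)_j}\ \prod_jw^{g_j}_{|K_j|+|I_j|}\big(y^{(K_j)},y_{I_j}\big).
\end{equation}
The inner sum runs over the partitions of $K$ into non-empty blocks $K_j$, the ways of distributing $I$ among these blocks, and the genera $g_j\geq0$, subject to:
\[
\sum_j\big(2g_j-2+2|K_j|+|I_j|\big)=2g-1+n.
\]
Each term on the left is nonnegative, and vanishes only for a factor $w_1^0=y$. Therefore:
\begin{equation}\label{leading}
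E_k=\sum_{j=1}^dw_n^g(y^{(j)},y_I)\;\mathrm e_{k-1}\big((y^{(i)})_{i\neq j}\big)+\cdots,
\end{equation}
where $\mathrm e_{k-1}$ is the elementary symmetric polynomial, and the dots involve only $w_{n'}^{g'}$ with $2g'-2+n'<2g-2+n$. By symmetry $E_k$ is a rational function of $p$. Its finite poles can only be $\pi(0)$, $0$, and the $\pi(y_i)$ for $i\in I$. We take $s\neq0$ small, and rule out the first two.

Near $p=\pi(0)$, exactly two sheets $y$ and $\iota(y)$ approach $0$. Terms containing neither of them are regular. In the other terms, we fix the set of remaining sheets in $K$, together with the factors that contain neither $y$ nor $\iota(y)$. The terms with exactly one of the two sheets then add up to a regular multiple of an expression \eqref{lin}. The terms with both add up to a regular multiple of an expression \eqref{quad}. In each case, some of the remaining sheets join the spectator variables. So $E_k$ is regular at $\pi(0)$.

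When $p\to0$, each sheet tends to $a_1$ or $a_2$, where $\dd x$ has a simple pole. Hence every factor tends to $0$, with two exceptions. The factor $w_1^0$ tends to $a_1$ or $a_2$. The factor $w_2^0$, evaluated on two sheets approaching $a_2$, tends to $(d-1)^{-2}\upsilon/(1-\upsilon)^2$ for a root of unity $\upsilon\neq1$. So $E_k$ is regular at $0$, and $E_k(0)$ is a polynomial in $s$.

Choose $\varrho>0$ smaller than all the $|y_i|^d$. We have shown that, for $s$ small:
\begin{equation}\label{cauchy}
\forall l\geq0,\qquad\oint_{|p|=\varrho}E_k(p)\,p^l\,\frac{\dd p}p\quad\text{is a polynomial in }s.
\end{equation}
On this circle the sheets are distinct, non-zero and holomorphic in $s$ near $0$. At $s=0$ they are the $d$-th roots of $p$. By induction, the dots in \eqref{leading} are holomorphic at $s=0$.

Suppose that $\omega_n^g$ has a pole at $s=0$. For generic $y_I$, the most polar coefficient of $w_n^g(y,y_I)$ is a non-zero function $f(y)$. By the normalization, $f$ is a polynomial in $1/y$ without constant term. At $s=0$, the factor $\mathrm e_{k-1}$ in \eqref{leading} equals $(-y^{(j)})^{k-1}$. So the most polar coefficient of \eqref{cauchy} gives:
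\[
\oint f(y)\,y^{k-1+dl}\,\frac{\dd y}y=0,\qquad1\leq k\leq d,\quad l\geq0.
\]
The exponent $k-1+dl$ takes all nonnegative integer values. Thus $f=0$, a contradiction. \hfill$\Box$

\medskip
Now take $(\ep_1,\ep_2)=(1,d-1)$ with $d>\max_im_i$. By Lemma~\ref{regular}, the left-hand side of \eqref{moments} is a polynomial in $s$. The right-hand side is a constant times $s^{\sum_im_i-(2g-2+n)}$, and its binomial coefficients are non-zero because $0<m_i/d<1$. So the vertex vanishes when this exponent is negative. The vertex is a homogeneous rational function of $(\ep_1,\ep_2)$, and we have found infinitely many ratios $\ep_2/\ep_1$ where it vanishes. Hence it vanishes identically. \hfill$\Box$

\subsection{Proof of Proposition~\ref{model}-$(ii)$}\label{proofii}

Let $\varsigma(v)=\frac{\sinh(v/2)}{v/2}$ and $x_\hbar=\sum_{i=1}^2\ep_i\,\varsigma(\hbar\partial_y/\ep_i)^{-1}\ln(y-a_i)$. We use the $x$--$y$ duality with logarithmic singularities, proposed in \cite{Ho} and proved in \cite{ABDKS}. For the curve \eqref{curve}, on which $\dd y$ has no zero, it states that for $g\geq1$:
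\begin{equation}\label{swap}
\omega_1^g=[\hbar^{2g}]\sum_{l\geq0}\Big(-\dd\circ\frac1{\dd x}\Big)^l\,[u^{l+1}]\,\exp\big(u\,\varsigma(u\hbar\partial_y)x_\hbar-ux\big)\,\dd y.
\end{equation}
Take $u=m/\kappa$ with $m$ a positive integer, and put $\nu_i=u\ep_i$. Integration by parts gives:
\begin{equation}\label{swap2}
\oint e^{ux}\,\omega_1^g=\frac1u\,[\hbar^{2g}]\oint\exp\big(u\,\varsigma(u\hbar\partial_y)x_\hbar\big)\,\dd y.
\end{equation}
We recall N\"orlund's identity:
\[
\exp\Big(\nu\,\frac{\varsigma(\nu\hbar\partial_y)}{\varsigma(\hbar\partial_y)}\ln y\Big)=\varsigma(\hbar\partial_y)^{-\nu-1}y^\nu.
\]
For a positive integer $\nu$, both sides equal $\prod_{j=1}^\nu\big(y+\hbar(j-\frac{\nu+1}2)\big)$. The general case follows by polynomiality in $\nu$ at each order in $\hbar$. So the last integrand in \eqref{swap2} is $\prod_i\varsigma(\hbar\partial_{a_i}/\ep_i)^{-\nu_i-1}(y-a_i)^{\nu_i}$, where $a_1,a_2$ are treated as independent variables. Moreover:
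\[
\oint\frac{\dd y}{2\ii\pi}\,(y-a_1)^{\nu_1}(y-a_2)^{\nu_2}=\binom{\nu_1}{m+1}(a_2-a_1)^{m+1},\qquad m(m+1)\binom{\nu_1}{m+1}=-\nu_1\nu_2\binom{\nu_1-1}{m-1}.
\]
Comparing with \eqref{moments}, we obtain for generic, hence for all, $\ep_1,\ep_2$:
\begin{equation}\label{onepoint}
\Big\langle\frac1{1-mz/\kappa}\Big\rangle_g=\kappa^2\Big(-\frac{\ep_1\ep_2}{\kappa^3}\Big)^g\,\prod_{j=1}^{2g-2}(m-j)\cdot[v^{2g}]\prod_{i=1}^2\varsigma(v/\ep_i)^{-1-m\ep_i/\kappa}.
\end{equation}
Both sides are polynomials in $m$, so we may also take $m=0$. For $g\geq2$, homogeneity and \eqref{var} give:
\[
(2g-2)\,\langle\,\rangle_g=\Big\langle\frac z{1-z/\kappa}\Big\rangle_g=\kappa\Big\langle\frac1{1-z/\kappa}\Big\rangle_g-\kappa\,\langle1\rangle_g=-\kappa\,\langle1\rangle_g.
\]
The result follows from \eqref{onepoint} at $m=0$, because $(2g-3)!\,[v^{2g}]\prod_i\varsigma(v/\ep_i)^{-1}=(\ep_1\ep_2)^{1-2g}\,\mathsf C_g$. \hfill$\Box$

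\subsection{Sums over graphs}

We now couple $r$ vertices, with colors $\alpha\in\{0,\ldots,r-1\}$. The initial data are a vector $Z=(Z_\alpha(z))_\alpha$ of power series with $Z_\alpha(0)$ invertible, and a matrix power series $A(z)$ with $A(0)=\mathbf 1$ and $A(z)A(-z)^T=\mathbf 1$. The two-point function is:
\begin{equation}
E(z,z')=\frac{\mathbf 1-A(z)A(z')^T}{z+z'}.
\end{equation}

\begin{definition}\label{graphsum}
For $g\geq2$, the \emph{free energy} $\mathcal F_g[A,Z]$ is $(\ep_1\ep_2\kappa)^{g-1}$ times the sum over connected stable graphs of genus $g$ without legs, with colored vertices, weighted by $1/|\mathrm{Aut}|$. An edge between colors $\alpha$ and $\alpha'$ carries $E_{\alpha\alpha'}(z,z')$. A vertex of genus $g'$ and color $\alpha$ applies $\langle\,\cdots\rangle_{g'}^{zZ_\alpha}$ to the variables of its half-edges.
\end{definition}

The free energy is unchanged if the colors are permuted. It is also unchanged if $Z_\alpha$ changes sign together with row and column $\alpha$ of $A$.

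Let $\cO=\cO'[[t]]$, where $\cO'$ is a commutative $\mathbb C$-algebra. We define:
\begin{equation}
\cV=\Big\{\sum_{m\geq1}\frac{b_m\,t^m}{\kappa-mz},\ \ b_m\in\cO\Big\}\subseteq\cO[[z]],\qquad
\per\Big(\sum_{m\geq1}\frac{b_m\,t^m}{\kappa-mz}\Big)=\sum_{m\geq1}\frac{b_m\,t^m}m.
\end{equation}
Modulo any power of $t$, an element $f\in\cV$ is a rational function of $z$. So the $b_m$ are unique, and $\per(f)=-\lim_{z\to\infty}zf(z)$ order by order in $t$.

\begin{hypothesis}\label{hyp}
The entries of $A$ and $Z$ belong to $\cO[[z]]$, and:
\begin{itemize}
\item[$(i)$] $Z_\alpha(0)$ is a unit of $\cO$ for $\alpha\neq0$;
\item[$(ii)$] $Z_0\in\cV$, and $\per(Z_0)/t$ is a unit of $\cO$;
\item[$(iii)$] the entries of row $0$ of $A$ belong to $\cO+\cV$.
\end{itemize}
\end{hypothesis}

Then $Z_0(0)/t$ is a unit, and $\mathcal F_g[A,Z]$ is an element of $\cO[t^{-1}]$.

\begin{proposition}\label{abstract}
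If Hypothesis~\ref{hyp} holds, then for any $g\geq2$:
\begin{equation}
\mathcal F_g[A,Z]-(-1)^{g-1}\,\mathsf C_g\,\per(Z_0)^{2-2g}\in\cO.
\end{equation}
\end{proposition}
\textbf{Proof.} We first study the vertices of color $0$. Write $Z_0=\sum_mb_mt^m/(\kappa-mz)$, $N=\per(Z_0)$ and $h=Nz/(\kappa-z)$. From the identity
\begin{equation}\label{pf}
\frac z{\kappa-mz}=\frac1m\Big(\frac\kappa{\kappa-mz}-1\Big),
\end{equation}
we get:
\[
f:=h-zZ_0=\kappa\sum_{m\geq2}\frac{b_mt^m}m\Big(\frac1{\kappa-z}-\frac1{\kappa-mz}\Big)\ \in\ \cV\cap t^2z\,\cO[[z]].
\]
By \eqref{var} and Taylor's formula:
\begin{equation}\label{taylor}
\langle f_1,\ldots,f_n\rangle_{g'}^{zZ_0}=\sum_{l\geq0}\frac{(N/\kappa)^{2-2g'-n-l}}{l!}\,\langle f_1,\ldots,f_n,\underbrace{f,\ldots,f}_{l}\rangle_{g'}.
\end{equation}
The sum converges $t$-adically, since $f$ is divisible by $t^2$. Assume that all the $f_i$ are in $\cV$, and expand each insertion on the series $t^m/(\kappa-mz)$. A term with $k=n+l$ insertions carries the power $t^{\sum_im_i-(2g'-2+k)}$. If $k\geq1$ and this power is negative, the term vanishes by Proposition~\ref{model}-$(i)$. So \eqref{taylor} lies in $\cO$ when $n\geq1$. When $n=0$, it equals $(N/\kappa)^{2-2g'}\langle\,\rangle_{g'}$ modulo $\cO$.

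We turn to the edges. Since $A(-z')A(z')^T=\mathbf 1$, we have:
\[
E(z,z')=-\frac{A(z)-A(-z')}{z+z'}\,A(z')^T.
\]
This divided difference kills constants, and sends $1/(\kappa-mz)$ to $m/((\kappa-mz)(\kappa+mz'))$. By $(iii)$:
\begin{equation}\label{edge}
E_{0\alpha}(z,z')=\sum_{m\geq1}\frac{t^m}{\kappa-mz}\,\frac{\varphi_{m,\alpha}(z')}{\kappa+mz'},
\end{equation}
where $\varphi_{m,\alpha}$ is an $\cO$-linear combination of the entries of row $\alpha$ of $A$. For $\alpha=0$ it belongs to $\cO+\cV$, and partial fractions in $z'$ give:
\[
E_{00}(z,z')=\sum_{m,j\geq1}\frac{b_{m,j}\,t^{m+j}}{(\kappa-mz)(\kappa-jz')}+\sum_{m\geq1}\frac{b'_m\,t^m}{(\kappa-mz)(\kappa+mz')},\qquad b_{m,j},\,b'_m\in\cO.
\]
Now $E_{00}$ is symmetric. Modulo any power of $t$ it has no pole at $z=-\kappa/m$, so it has none at $z'=-\kappa/m$. Hence all the $b'_m$ vanish.

Thus, in a graph with at least one edge, every vertex of color $0$ receives at least one insertion, and all its insertions are in $\cV$. The other vertices take values in $\cO$ by $(i)$. So the only graph that can contribute a pole is the single vertex of color $0$ without edges. Modulo $\cO$, it contributes $(\ep_1\ep_2\kappa)^{g-1}(N/\kappa)^{2-2g}\langle\,\rangle_g$, and we conclude with Proposition~\ref{model}-$(ii)$. \hfill$\Box$

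\section{Toric Calabi--Yau threefolds}\label{S3}

\subsection{The model}

Let $X$ be a smooth semi-projective toric Calabi--Yau threefold. Its fan is the cone over a triangulation of a lattice polygon $\Delta$ into $r$ unimodular triangles. Let $\cA=\Delta\cap\mathbb Z^2$, and let $\cA^\circ$ be the set of interior points. The indices $a,b$ run over $\cA$, and the indices $i,j,k$ over $\cA^\circ$. We denote by $D_a$ the equivariant classes of the toric divisors, and by $(\cdot,\cdot)$ the equivariant pairing. The parameters of the three-dimensional torus are defined by:
\begin{equation}
\sum_aa\,D_a=\mu=(\mu_1,\mu_2),\qquad\sum_aD_a=\kappa.
\end{equation}
The divisors $D_i$ are compact surfaces. So, for degree reasons:
\begin{equation}\label{iso}
(D_i,1)=(D_i,D_a)=0.
\end{equation}

Following \cite{BS}, we give $\mathbb C^2$ the tangent weights $-\ep_1,-\ep_2$. We impose $\kappa=\ep_1+\ep_2$, so that $X\times\mathbb C^2$ is equivariantly Calabi--Yau. For $\tau=\sum_a\tau_aD_a$, the \emph{refined potentials} are defined by localization:
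\begin{equation}\label{Fg}
F_g(\tau)=\sum_{\beta,n}\frac1{n!}\int_{[\overline{\mathcal M}_{g,n}(X,\beta)]^{\mathrm{vir}}}\frac{\Lambda_g(-\ep_1)\Lambda_g(-\ep_2)}{\ep_1\ep_2}\prod_{l=1}^n\mathrm{ev}_l^*\tau.
\end{equation}
Apart from the terms of degree $\beta=0$, they are series in the $e^{\tau\cdot\beta}$. We write $\partial_a=\partial/\partial\tau_a$.

The mirror curve is the zero set in $(\mathbb C^*)^2$ of $P(x)=\sum_aq_a\,x_1^{a_1}x_2^{a_2}$. Near the large radius limit, the mirror map is:
\begin{equation}\label{mirror}
\tau_a=\ln q_a+[x^0]\,\ln\Big(1+\sum_{b\neq a}\frac{q_b}{q_a}\,x^{b-a}\Big).
\end{equation}
The dual periods are $\tau_i^\vee=\ep_1\ep_2\,\partial_iF_0$. They do not depend on the equivariant parameters, since $D_i$ is compact and the evaluation maps are proper. If $\star$ is the quantum product of $X$, then:
\begin{equation}\label{yuk}
\partial_a\partial_b\tau_i^\vee=(D_a\star D_b,D_i).
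\end{equation}
By genus $0$ mirror symmetry \cite{CKYZ,FLZ}, the functions $\tau_a,\tau_i^\vee$ can be continued along any path on which the mirror curve is nondegenerate. The periods of $\dd\ln x_1\wedge\dd\ln x_2$ over $2$-chains with boundary on the curve are affine combinations of them.

\subsection{Frames and conifold points}

We recall the change of polarization of \cite{ABK}, in the form used for the refined theory.

\begin{definition}\label{frame}
A \emph{frame} is a system of functions $\tilde\tau_a$, where $\tilde\tau_a=\tau_a$ for $a\notin\cA^\circ$ and:
\[
\tilde\tau_i=\sum_a\mathsf e_{ia}\tau_a+\sum_j\mathsf m_{ij}\tau_j^\vee+\mathrm{constant}.
\]
The coefficients are constants such that $\sum_j\mathsf e_{ij}\mathsf m_{kj}$ is symmetric in $i,k$, and such that $J=(\partial_j\tilde\tau_i)_{i,j}$ is generically invertible. The \emph{propagator} is the symmetric matrix $G=-J^{-1}\mathsf m$.

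For $g\geq2$, the \emph{potential in this frame} $\widetilde F_g$ is the sum over connected stable graphs of genus $g$ without legs, weighted by $1/|\mathrm{Aut}|$. An edge carries $\ep_1\ep_2\,G_{ij}$, a vertex of genus $g'$ carries $\partial_{i_1}\cdots\partial_{i_n}F_{g'}$, and all indices are summed over $\cA^\circ$.
\end{definition}

\begin{definition}
We call $q^*\in\mathbb C^{\cA}$ a \emph{conifold point} if:
\begin{itemize}
\item[$\bullet$] the coefficients of $P$ at the vertices of $\Delta$ are non-zero, and the restriction of $P$ to each edge of $\Delta$ has simple roots;
\item[$\bullet$] the curve $P=0$ has exactly one singular point $x^*$ in $(\mathbb C^*)^2$, and it is a node.
\end{itemize}
\end{definition}

For $q$ near $q^*$, the Morse lemma gives coordinates $\zeta=(\zeta_1,\zeta_2)$ near $x^*$, holomorphic in $q$, such that:
\begin{equation}\label{morse}
P=\delta(q)-\zeta_1^2-\zeta_2^2,\qquad\dd\ln x_1\wedge\dd\ln x_2=\rho(\zeta)\,\dd\zeta_1\wedge\dd\zeta_2.
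\end{equation}
For a tangent vector $\xi$ at $q^*$ we have $\xi(\delta)=(\xi P)(x^*)$, so $\dd\delta\neq0$. The \emph{vanishing period} is the integral over the vanishing disc:
\begin{equation}\label{deft}
t=\frac1{2\ii\pi}\int_{\sqrt\delta\,\mathbb D}\rho(\zeta)\,\dd\zeta_1\wedge\dd\zeta_2,\qquad\mathbb D=\{\zeta\in\mathbb R^2,\ \zeta_1^2+\zeta_2^2\leq1\}.
\end{equation}
It is defined up to sign, and $t/\delta$ is holomorphic and non-zero at $q^*$. We fix a path of nondegenerate curves from large radius to a neighborhood of $q^*$.

\begin{definition}\label{cframe}
A frame is a \emph{conifold frame} if, after continuation along the path, the $\tilde\tau_a$ extend to holomorphic coordinates at $q^*$, and $t$ is an affine function of them.
\end{definition}

In the usual geometric description, the $\tilde\tau_i$ are the $A$-periods for a marking of the mirror curve in which the vanishing cycle is an $A$-cycle. When $\Delta$ has one interior point, it suffices to take $\tilde\tau_i=t$ (see Section~\ref{S4}).

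\subsection{Result}

\begin{theorem}\label{main}
Assume $\ep_1\ep_2(\ep_1+\ep_2)\neq0$. Let $q^*$ be a conifold point, choose a conifold frame, and let $\mu$ be generic. Then, for any $g\geq2$, the potential $\widetilde F_g$ has a meromorphic continuation along the path, and
\begin{equation}
\widetilde F_g-\frac{\mathsf C_g}{t^{2g-2}}\quad\text{is holomorphic at }q^*.
\end{equation}
\end{theorem}

The rest of the section is devoted to the proof. We write $\widetilde F_g$ as a free energy in the sense of Definition~\ref{graphsum}, and then check Hypothesis~\ref{hyp}.

\subsection{Some results of mirror symmetry}

Let $W=x_3P(x)-\mu_1\ln x_1-\mu_2\ln x_2-\kappa\ln x_3$. The following statement combines Givental's formula \cite{Gi,Zo} with the equivariant mirror theorem for toric varieties \cite{CCIT,FLZ}.

\begin{theorem}\label{givental}
For generic $\mu$ and $q$ near large radius, the equivariant CohFT $\Omega$ of $X$ at $\tau(q)$ is convergent and semisimple. Its idempotents, rescaled to vectors $e_\alpha$ of norm $1$, are indexed by the $r$ critical points of $W$. The CohFT is obtained from its topological part by the unit-preserving action of an $R$-matrix. If $W_\alpha$ are the critical values, the series $S_\alpha(\phi)=e^{-W_\alpha/z}\,(R^{-1}(z)\phi,e_\alpha)$ satisfy, for constant $\phi$:
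\begin{equation}\label{qde}
S_\alpha(1)=\frac1{(2\pi z)^{3/2}}\int_\alpha e^{-W/z}\prod_{l=1}^3\dd\ln x_l,\qquad-z\,\partial_aS_\alpha(\phi)=S_\alpha(D_a\star\phi).
\end{equation}
Here $\int_\alpha$ is the formal stationary phase expansion at the critical point $\alpha$.
\end{theorem}

In the variable $x_3'=x_3P$, we have $W=(x_3'-\kappa\ln x_3')+\Phi$, where:
\begin{equation}
\Phi=\kappa\ln P-\mu_1\ln x_1-\mu_2\ln x_2.
\end{equation}
Let $x_\alpha$ and $u_\alpha$ be the critical points and critical values of $\Phi$. We define power series $Z_\alpha(z)$ by:
\begin{equation}\label{defZ}
e^{-u_\alpha/z}\,Z_\alpha(z)=\frac1{2\pi z}\int_\alpha e^{-\Phi/z}\,\dd\ln x_1\,\dd\ln x_2.
\end{equation}
The integral over $x_3'$ is a Gamma integral independent of $q$. Hence $(R^{-1}(z)1,e_\alpha)=\kappa^{-1/2}\,r_\kappa(z)\,Z_\alpha(z)$.

For a vector field $\xi$ on the space of $q$, let $\cD_\xi$ act on the component $\alpha$ of a vector by:
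\begin{equation}\label{defD}
\cD_\xi=\xi(u_\alpha)-z\,\xi,\qquad\xi(u_\alpha)=\kappa\,\frac{\xi P}P(x_\alpha).
\end{equation}
Given a frame, we call a vector field \emph{flat} if it is constant in the coordinates $\tilde\tau$.

\begin{lemma}\label{change}
Let $M(z)$ be an $r\times r$ matrix whose columns have the form $\cD_\xi\cD_\eta Z$ with $\eta$ flat. If $M(0)$ is invertible, then $A(z)=M(z)M(0)^{-1}$ satisfies $A(z)A(-z)^T=\mathbf 1$, and $\widetilde F_g=\mathcal F_g[A,Z]$.
\end{lemma}
\textbf{Proof.} We realize the change of frame as an $R$-matrix action, as is done for local $\mathbb P^2$ in \cite{CI}. Put:
\[
U(z)\phi=\phi-z\sum_{i,j}(\phi,D_i)\,G_{ij}\,D_j.
\]
By \eqref{iso} and the symmetry of $G$, the operator $U$ is symplectic and fixes $1$. The $R$-matrix $U^{-1}$ has edge term $\sum_{i,j}G_{ij}\,D_i\otimes D_j$. On a boundary stratum, the Hodge factor in \eqref{Fg} splits over the vertices, with an extra factor $\ep_1\ep_2$ per edge. So Definition~\ref{frame} reads:
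\begin{equation}\label{Ftilde}
\widetilde F_g=\int_{\overline{\mathcal M}_g}\frac{\Lambda_g(-\ep_1)\Lambda_g(-\ep_2)}{\ep_1\ep_2}\,(U^{-1}.\Omega)_g.
\end{equation}
The CohFT $U^{-1}.\Omega$ has the same topological part as $\Omega$, and its inverse $R$-matrix is $R^{-1}U$.

By the chain rule and \eqref{yuk}, the Hessian of a function $f$ in the coordinates $\tilde\tau$ is the tensor:
\[
\widetilde{\mathrm{Hess}}f\,(\partial_a,\partial_b)=\partial_a\partial_bf+\sum_{i,j}(D_a\star D_b,D_i)\,G_{ij}\,\partial_jf.
\]
We map vector fields to cohomology classes by $\partial_a\mapsto D_a$. Then \eqref{qde} gives $z^2\,\widetilde{\mathrm{Hess}}\,S_\alpha(1)\,(\xi,\eta)=S_\alpha(U(z)(\xi\star\eta))$. When $\eta$ is flat, the left-hand side is $z^2\,\xi\eta\,S_\alpha(1)$. Therefore:
\[
\big(R^{-1}(z)U(z)(\xi\star\eta),e_\alpha\big)=\kappa^{-1/2}\,r_\kappa(z)\,(\cD_\xi\cD_\eta Z)_\alpha.
\]
Since $\xi\star\eta$ does not depend on $z$, the matrix of $R^{-1}U$ in the basis $(e_\alpha)$ is $r_\kappa(z)A(z)$. This proves the relation $A(z)A(-z)^T=\mathbf 1$.

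By \eqref{stirling}, the scalar $r_\kappa$ produces the class $\kappa^{-g}\Lambda_g(\kappa)$. The factor $\kappa^{-1/2}$ in the dilaton shift produces $\kappa^{g-1}$. So \eqref{Ftilde} is the integral of $(\ep_1\ep_2\kappa)^{g-1}\Theta_g$ against Givental's graph sum with edges $E$ and dilaton shifts $zZ_\alpha$. This is $\mathcal F_g[A,Z]$. \hfill$\Box$

\subsection{The critical points}

We now work near $q^*$ in a conifold frame. Let $(t,\sigma_1,\sigma_2,\ldots)$ be coordinates that are affine in $\tilde\tau$. Let $L$ be the space of Laurent polynomials supported on $\cA$, and $L_0$ the subspace of those that vanish at $x^*$. At $q^*$, the map $\xi\mapsto\xi P$ identifies the tangent space with $L$, and the span of the $\partial_{\sigma_l}$ with $L_0$.

\begin{lemma}\label{points}
For generic $\mu$ and $q$ near $q^*$, the equations $\kappa\,x_l\partial_{x_l}P=\mu_lP$ for $l=1,2$ have $r$ simple solutions $x_0,\ldots,x_{r-1}$ in $(\mathbb C^*)^2$, holomorphic in $q$. They can be numbered so that:
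\begin{itemize}
\item[$(i)$] $x_0(q^*)=x^*$, and $P(x_0)=\delta+O(\delta^2)$;
\item[$(ii)$] $P(x_\alpha)\neq0$ at $q^*$, for $\alpha\neq0$;
\item[$(iii)$] at $q^*$, the vectors $\big((ff')(x_\alpha)\big)_{\alpha\neq0}$ with $f\in L_0$ and $f'\in L$ span $\mathbb C^{r-1}$.
\end{itemize}
\end{lemma}
\textbf{Proof.} Let $Y$ be the projective toric surface of $\Delta$, and $\mathsf L$ its ample line bundle. We have $H^0(\mathsf L)=L$ and $\mathsf L\cdot\mathsf L=r$. At $q^*$, the three sections $P$, $x_1\partial_{x_1}P$, $x_2\partial_{x_2}P$ have no common zero on the boundary of $Y$, by the conditions on edges and vertices. Their only common zero is thus $x^*$, and they define a morphism $Y\setminus\{x^*\}\to\mathbb P^2$.

The zero scheme $\Sigma\subset Y$ of our two equations consists of $x^*$ and the fiber over $[\kappa:\mu_1:\mu_2]$. For generic $\mu$, this fiber is finite, reduced and disjoint from the boundary. It avoids the curve $P=0$, since $\kappa\neq0$. The point $x^*$ is a simple solution, because the Hessian of $P$ is invertible there. So $\Sigma$ consists of $r$ simple points, and they deform holomorphically with $q$. When $\delta=0$, the solution $x_0$ is the node. Hence $\zeta(x_0)=O(\delta)$, which gives $(i)$.

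For $(iii)$, we use the Koszul sequence:
\[
0\longrightarrow\mathcal O_Y\longrightarrow\mathsf L^{\oplus2}\longrightarrow\mathcal I_\Sigma\otimes\mathsf L^2\longrightarrow0.
\]
On a toric surface, $H^1(\mathsf L)=H^2(\mathcal O_Y)=0$. Hence $H^1(\mathcal I_\Sigma\otimes\mathsf L^2)=0$, and sections of $\mathsf L^2$ take arbitrary values on $\Sigma$. Since $\Delta$ has a unimodular triangulation, $H^0(\mathsf L^2)$ is spanned by products of two elements of $L$. Those sections that vanish at $x^*$ are therefore spanned by $L_0\cdot L$. \hfill$\Box$

\medskip
For $\delta\neq0$, these solutions are the critical points of $\Phi$, and they are nondegenerate. For $\alpha\neq0$, the function $u_\alpha$ and the coefficients of $Z_\alpha$ are holomorphic at $q^*$, and $Z_\alpha(0)\neq0$ there. For $\alpha=0$, the function $u_0-\kappa\ln t$ is holomorphic at $q^*$.

\subsection{Expansion at the node}

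Let $\cO=\mathbb C\{\sigma\}[[t]]$ be the $t$-adic completion of the ring of holomorphic germs at $q^*$.

\begin{lemma}\label{node}
The coefficients of $Z_0(z)$ are holomorphic at $q^*$. We have $Z_0\in\cV$ and $\per(Z_0)=\pm\ii t$.
\end{lemma}
\textbf{Proof.} In the coordinates \eqref{morse}, put $\ell(\zeta)=\mu_1\ln x_1+\mu_2\ln x_2$ and $K(\zeta)=\rho(\zeta)\,e^{(\ell(\zeta)-\ell(0))/z}$. After rescaling $\zeta$ by $\sqrt\delta$, the definition \eqref{defZ} becomes:
\[
Z_0=\frac{\delta\,e^{v/z}}{2\pi z}\int(1-\zeta_1^2-\zeta_2^2)^{-\kappa/z}\,K(\sqrt\delta\,\zeta)\,\dd\zeta_1\dd\zeta_2,\qquad v=u_0-\kappa\ln\delta+\ell(0).
\]
By Lemma~\ref{points}, $v$ is holomorphic and divisible by $\delta$. The phase is now a holomorphic deformation, with parameter $\sqrt\delta$, of the Morse function $\kappa\ln(1-\zeta_1^2-\zeta_2^2)$. The integral is even in $\sqrt\delta$, so the coefficients of $Z_0$ are holomorphic.

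Formal stationary phase commutes with derivatives in the parameters. We may therefore expand $K(\sqrt\delta\,\zeta)$ in powers of $\sqrt\delta$ under the integral. By rotation invariance, $K$ can be replaced by its angular average $\sum_kK_k(1/z)\,(\zeta_1^2+\zeta_2^2)^k$, where $K_k$ is a polynomial with holomorphic coefficients. Each term is then the Laplace expansion of a Beta integral over $\mathbb D$. Up to the overall sign of $Z_0$:
\begin{equation}
Z_0=\frac{e^{v/z}}{2z}\sum_{k\geq0}\frac{k!\,K_k(1/z)\,\delta^{k+1}}{\prod_{m=1}^{k+1}(m-\kappa/z)}.
\end{equation}
Modulo any power of $t$, the right-hand side is a rational function of $z$ that vanishes at infinity. Away from $z=0$, it has only simple poles at the points $\kappa/m$, and the residue at $\kappa/m$ is divisible by $t^m$. It has no pole at $z=0$, because $Z_0$ is a power series. So $Z_0\in\cV$. Finally, by \eqref{deft}:
\[
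\lim_{z\to\infty}zZ_0=\sum_{k\geq0}\frac{K_k(0)\,\delta^{k+1}}{2(k+1)}=\frac1{2\pi}\int_{\sqrt\delta\,\mathbb D}\rho\,\dd\zeta_1\dd\zeta_2=\ii t.
\]
\hfill$\Box$

\begin{lemma}\label{row}
If $\eta$ is flat and $\xi\in\{t\partial_t,\partial_{\sigma_1},\partial_{\sigma_2},\ldots\}$, then $(\cD_\xi\cD_\eta Z)_0\in\cO+\cV$.
\end{lemma}
\textbf{Proof.} For $b\in\cO$, we have:
\[
\Big(\frac\kappa t-z\,\partial_t\Big)\frac{b\,t^m}{\kappa-mz}=b\,t^{m-1}-\frac{z\,t^m\,\partial_tb}{\kappa-mz},\qquad
-z\,\partial_{\sigma_l}\frac{b\,t^m}{\kappa-mz}=-\frac{z\,t^m\,\partial_{\sigma_l}b}{\kappa-mz}.
\]
Recall that $u_0-\kappa\ln t\in\cO$. With \eqref{pf}, we deduce that on the component $0$, for any holomorphic vector field $\eta'$:
\begin{equation}\label{DV}
\forall f\in\cV,\qquad\cD_{\eta'}f\in\eta'(\per f)+\cV.
\end{equation}
By Lemma~\ref{node}, $\cD_\eta Z_0=c+f$ with $f\in\cV$ and $c=\pm\ii\,\eta(t)$. Here $c$ is a constant, because $\eta$ is flat and $t$ is affine in $\tilde\tau$. Hence $\cD_\xi c=c\,\xi(u_0)$, which belongs to $\cO$ for the listed fields $\xi$. Finally, $\cD_\xi f\in\cO+\cV$ by \eqref{DV}. \hfill$\Box$

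\subsection{Proof of Theorem~\ref{main}}

Consider the columns $\cD_\xi\cD_\eta Z$ with $\xi$ and $\eta$ as in Lemma~\ref{row}. Their coefficients are holomorphic at $q^*$. At $z=0$, their entries are $\xi(u_\alpha)\,\eta(u_\alpha)\,Z_\alpha(0)$. We evaluate these vectors at $q^*$.
\begin{itemize}
\item[$\bullet$] For $(\xi,\eta)=(t\partial_t,\partial_t)$, the entries with $\alpha\neq0$ vanish. The entry $\alpha=0$ is the value of $\kappa^2Z_0(0)/t$, which is non-zero by Lemma~\ref{node}.
\item[$\bullet$] For $\xi=\partial_{\sigma_l}$ and $\eta$ flat, the projections on the entries $\alpha\neq0$ span $\mathbb C^{r-1}$, by \eqref{defD} and Lemma~\ref{points}-$(iii)$.
\end{itemize}
So we can choose $r$ columns forming a matrix $M(z)$ such that $M(0)$ is invertible at $q^*$. Let $A(z)=M(z)M(0)^{-1}$.

By analytic continuation, $M(0)$ is also generically invertible near large radius, where Lemma~\ref{change} applies. The free energy $\mathcal F_g[A,Z]$ is symmetric in the critical points and independent of the signs of the $Z_\alpha$. It is therefore a rational function of $q$ and of finitely many derivatives of $\tilde\tau$. This gives the meromorphic continuation of $\widetilde F_g$, and both conclusions of Lemma~\ref{change} persist along the path.

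At $q^*$, Hypothesis~\ref{hyp} holds: $(i)$ by Lemma~\ref{points}, $(ii)$ by Lemma~\ref{node}, and $(iii)$ by Lemma~\ref{row}. Since $\per(Z_0)^2=-t^2$, Proposition~\ref{abstract} gives $\widetilde F_g-\mathsf C_g\,t^{2-2g}\in\cO$. This difference is a meromorphic germ whose only possible pole is along $t=0$. Hence it is holomorphic. \hfill$\Box$

\section{Local del Pezzo surfaces}\label{S4}

\subsection{All values of the parameters}

Let $X$ be the canonical bundle of a toric del Pezzo surface. Then $\cA^\circ$ is a single point, which we place at the origin. At any conifold point, $\partial t/\partial q_0\neq0$. The other $\tau_a$ depend only on the edge polynomials. They are sums of logarithms of vertex coefficients and of simple roots, so they are local coordinates on the boundary coefficients. Hence $\tilde\tau_0=t$ defines a conifold frame. We remove from $F_g$, for $g\geq2$, its constant term of degree $\beta=0$.

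\begin{corollary}\label{dP}
For any $g\geq2$, the function $\ep_1\ep_2\,\widetilde F_g$ is a polynomial in $(\ep_1,\ep_2,\mu)$. For all values of these parameters, $\ep_1\ep_2\,(\widetilde F_g-\mathsf C_g\,t^{2-2g})$ is holomorphic at the conifold point.
\end{corollary}
\textbf{Proof.} Stable maps of non-zero degree factor through the surface, so their moduli spaces are proper. In degree zero, an insertion of $D_0$ has compact support. So every vertex in Definition~\ref{frame} is a homogeneous polynomial in the parameters, divided by $\ep_1\ep_2$. The propagator $G$ does not depend on the parameters. A connected graph with $k$ vertices has at least $k-1$ edges. Hence $\ep_1\ep_2\,\widetilde F_g$ is a polynomial, and so is $\ep_1\ep_2\,\mathsf C_g$.

The coefficients of $\ep_1\ep_2\,(\widetilde F_g-\mathsf C_g\,t^{2-2g})$ are linear combinations of its values at finitely many generic parameters. These values are holomorphic by Theorem~\ref{main}. \hfill$\Box$

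\medskip
The corollary includes $\mu=0$, where the torus scales only the fibers of $X$. It also includes the unrefined case $\ep_1+\ep_2=0$ and the Nekrasov--Shatashvili limit $\ep_2=0$.

\subsection{The local projective plane}

Here we may take $P=q_0+x_1+x_2+(x_1x_2)^{-1}$. It has a node at $x=(1,1)$ when $q_0=-3$, and the Hessian of $P$ in logarithmic coordinates has determinant $3$ there. Let $t_c$ be the vanishing period with the usual normalization $t_c\sim1+27q_0^{-3}$. Then \eqref{deft} gives $t^2=-t_c^2/3$, and for all $g\geq2$:
\begin{equation}
\widetilde F_g=\frac{(-3)^{g-1}\,\mathsf C_g}{t_c^{2g-2}}+O(1).
\end{equation}
Up to normalization conventions, this is the full conifold asymptotics conjectured in \cite{BS}. For instance:
\[
\widetilde F_2=\Big(-\frac{7\kappa^4}{1920\,\ep_1\ep_2}+\frac{7\kappa^2}{480}-\frac{\ep_1\ep_2}{80}\Big)\frac1{t_c^2}+O(1).
\]

\section{Conclusion}\label{S5}

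We have proved the refined gap at one-nodal degenerations of toric mirror curves. The refinement simplifies the local geometry: for $\ep_1+\ep_2\neq0$, a single critical point approaches the node, and the $R$-matrix has no pole there. All the singularities come from one vertex, and the loop equations remove them as soon as this vertex has a leg.

Some cases are not covered. For a general toric threefold we assumed $\ep_1+\ep_2\neq0$ and $\mu$ generic; the unrefined case is the subject of \cite{CCFZ1,CCFZ2}. We have not treated orbifolds, or points where several nodes form at once. Our potentials are those of equivariant Gromov--Witten theory, and we do not discuss their comparison with sheaf-theoretic refined invariants. On the other hand, Proposition~\ref{abstract} makes no reference to toric geometry, and it applies to any graph sum satisfying Hypothesis~\ref{hyp}.

\appendix

\section{Checks in low genus}\label{appA}

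These computations test the signs in \eqref{swap} and the constant in Proposition~\ref{model}. Take $\kappa=1$, and put $c=1/(\ep_1\ep_2)$ and $p=1-c$.

In genus $1$, we have $\Theta_1=1-p\lambda_1$. Definition~\ref{vertex} gives $\langle1/(1-mz)\rangle_1=(m-1-p)/24$, which agrees with \eqref{onepoint}.

In genus $2$, we have $\Theta_2=1-p\lambda_1+\frac{p^2}2\lambda_1^2+\frac c2\lambda_1^3$. The integrals needed are:
\begin{gather*}
\textstyle\int\psi_1^4=\frac1{1152},\qquad\int\psi_1^2\psi_2^3=\frac{29}{5760},\qquad\int\psi_1^2\psi_2^2\psi_3^2=\frac7{240},\\
\textstyle\int\lambda_1\psi_1^3=\frac1{480},\qquad\int\lambda_1\psi_1^2\psi_2^2=\frac5{576},\qquad\int\lambda_1^2\psi_1^2=\frac7{2880},\qquad\int\lambda_1^3=\frac1{2880}.
\end{gather*}
They give:
\[
\langle\,\rangle_2=-\frac{4+13p+7p^2-c}{5760}=-\frac{24-28c+7c^2}{5760}=-c\,\mathsf C_2,
\]
as stated in Proposition~\ref{model}-$(ii)$.

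\section{Table of notations}\label{appB}

\begin{tabular}{lll}
\textit{Reference}&\textit{Notation}&\textit{Name}\\\hline
Eq.~\ref{gap}&$\mathsf C_g$&coefficient of the pole\\
Section~\ref{S2}&$\kappa$, $\Theta_g$&$\ep_1+\ep_2$, cubic Hodge class\\
Def.~\ref{vertex}&$\langle\,\cdots\rangle_g^h$&vertex with dilaton shift $h$\\
Def.~\ref{graphsum}&$\mathcal F_g[A,Z]$&free energy of a sum over graphs\\
Hyp.~\ref{hyp}&$\cV$, $\per$&allowed insertions at color $0$, and their period\\\hline
Eq.~\ref{Fg}&$F_g$&refined Gromov--Witten potential\\
Def.~\ref{frame}&$\tilde\tau$, $G$, $\widetilde F_g$&frame, propagator, potential in the frame\\
Eq.~\ref{deft}&$t$&vanishing period\\
Eq.~\ref{defZ}&$u_\alpha$, $Z_\alpha$&critical values and stationary phase series
\end{tabular}

\end{document}
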